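\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\st}{st}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}

\title[Word measures on finite soluble groups]{Word Measures on Finite Soluble Groups Determine Automorphism Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
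Let $F$ be a free group of finite rank. We prove that two tuples of elements of $F$ that induce the same measure on every finite soluble group differ by an automorphism of $F$. This establishes the word measure conjecture of Amit--Vishne and Shalev in a stronger form, and it shows that every $\Aut(F)$-orbit is closed in the prosoluble topology.

The proof has two parts. We first construct soluble quotients of Fox modules from points of varieties twisted by the Frobenius map. We then use these quotients to recover the relative JSJ decomposition of a word from the prosoluble completion of $F$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group with a finite basis $X$, and let $h=(h_1,\ldots,h_t)\in F^t$. For a finite group $G$, the \textbf{measure induced by $h$} is the distribution $\mu_{h,G}$ of $\phi(h)\in G^t$, where $\phi\colon F\to G$ is a uniformly random homomorphism. Two tuples are \textbf{automorphic} if an automorphism of $F$ takes one to the other. Automorphic tuples induce the same measures, and one would like to know which finite groups are needed to reverse this statement.

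\begin{question}\label{question}
Which families $\mathcal F$ of finite groups have the property that
\[
\mu_{h,G}=\mu_{h',G}\ \text{ for all }G\in\mathcal F
\quad\Longrightarrow\quad h\text{ and }h'\text{ are automorphic}\,?
\]
\end{question}

Suppose first that $h'$ is \textbf{primitive}, that is, part of a basis, so that $\mu_{h',G}$ is uniform. This case is the question from which de la Nuez Gonz\'alez and Jaikin-Zapirain start in \cite{NJ26}. Puder and Parzanchevski \cite{PP15} showed that the symmetric groups suffice. Jaikin-Zapirain \cite{Ja22} showed that the soluble groups suffice when $t=\rk F$, and Ernst-West, Puder and Seidel \cite{EPS21} treated the groups $\mathrm{GL}_n(q)$ for a single word in rank two.

For arbitrary words and the family of all finite groups, a positive answer is the word measure conjecture; see \cite[Question~2.2]{AV11} and \cite[Conjecture~4.2]{Sh13}. Beyond primitive words, it has been verified for the commutator and its powers \cite{HMP20}, for surface words \cite{Wi21}, and for partial surface words \cite{AF25}. Very recently, Xu \cite{Xu26} proved its analogue for closed orientable surface groups and obtained the case $\rk F=2$. The general case is recorded there as open.

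We prove the conjecture, and we show that soluble groups are enough.

\begin{theorem}\label{main}
Let $h,h'\in F^t$. If $\mu_{h,G}=\mu_{h',G}$ for every finite soluble group $G$, then $h$ and $h'$ are automorphic.
\end{theorem}

\begin{corollary}\label{cor}
Every $\Aut(F)$-orbit in $F^t$ is closed in the prosoluble topology. A tuple that induces the uniform measure on every finite soluble group is primitive.
\end{corollary}

The soluble groups cannot be replaced by the nilpotent groups, or by those of bounded derived length. Indeed, if $F=\langle x,y\rangle$ and $u$ lies in the $n$th derived subgroup, $n\geq1$, then $xu$ induces the uniform measure on nilpotent groups and on groups of derived length at most $n$. However, $xu$ is primitive only when it is conjugate to $x$.

The usual source of finite quotients of a free group is Marshall Hall's theorem, which gives no control over their composition factors. The same is true of its linear analogue, the residual finiteness of finitely presented $\mathbb F_q[F]$-modules (see \cite{NJ26}). A finitely presented module need not have any nonzero quotient with soluble action: consider a finite simple module on which $F$ acts through an insoluble group. Our second result says that the modules arising from Fox calculus behave better.

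Put $k=\mathbb F_2$, and write $h_j-1=\sum_{x\in X}(x-1)a_{xj}$ in $k[F]$. The \textbf{Fox module} of $h$ is the left module
\[
L_h=k[F]^t\Big/\sum_{x\in X}k[F]\,(a_{x1},\ldots,a_{xt}).
\]

\begin{theorem}\label{fox}
Suppose that $h$ is a basis of the subgroup it generates. Then every nonzero element of $L_h$ survives in a finite quotient module on which $F$ acts through a soluble group.
\end{theorem}

Theorem~\ref{fox} is proved in Section~\ref{s:modules}. We view a partial module, in the sense of \cite{NJ26}, as a system of equations on a covering graph. We solve this system on an infinite cyclic cover supplied by Kielak's fibring theorem, and we make the solution periodic with Hrushovski's theorem on the Frobenius map. The idea of producing finite quotients from points on which a map agrees with a power of Frobenius is due to Borisov and Sapir \cite{BS05}. The passage from extremal ideals to subgroups is in the spirit of \cite{Ja24}.

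Sections~\ref{s:patterns}--\ref{s:proof} deduce Theorem~\ref{main}. The finite linear relations among the conjugates of a word are visible in the prosoluble completion, and we show that they determine the JSJ decomposition together with its rigid pieces. Here we use the line patterns of Otal, Cashen and Macura \cite{CM11,Ca16}. Deleting lines in a finite cover is a device of Wilton \cite{Wi12}.

\subsection*{Conventions}
Free groups carry the prosoluble topology, and $\Gamma$ denotes the prosoluble completion of $F$. A bar over a subgroup denotes its closure in $\Gamma$. The letter $U$ denotes an open normal subgroup of $F$, and ``for small $U$'' means for all such $U$ inside some fixed one. We write $U^n$ for the subgroup generated by $n$th powers. The Cayley tree $T$ has vertex set $F$ and an edge $(g,x)$ joining $g$ to $gx$.

\section{Soluble quotients of modules}\label{s:modules}

\subsection{Skew group rings}

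Let $K\supseteq k$ be a field on which $F$ acts, and let $R=K*F$ be the skew group ring. Submodules of free $R$-modules are free of a well-defined rank. Hence a finitely presented module $L\cong R^a/R^b$ has an Euler characteristic $\chi(L)=a-b$, which is additive.

The \textbf{inner rank} of a matrix is the least $n$ such that it factors through $R^n$. Fix a bi-invariant order on $F$. Let $\cE^+$ and $\cE^-$ be the Malcev--Neumann division rings of series $\sum_g ga_g$ whose support is well-ordered for this order and for its reverse, respectively. By Lewin's theorem, the rank of an $R$-matrix over $\cE^\pm$ equals its inner rank. These facts hold for every crossed product of a division ring with $F$; see \cite{Le74} and the account in \cite{HL20}.

We need two further results. The \textbf{Novikov ring} of a homomorphism $\psi\colon F_1\to\Z$ consists of the series over $F_1$ that have finitely many terms with $\psi\leq n$ for each $n$.

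\begin{theorem}[Kielak, Jaikin-Zapirain]\label{kielak}
Let $\cE$ be a division ring, and let $D$ be an $a\times a$ matrix of inner rank $a$ over $\cE[F]$. There exist a normal subgroup $F_1\leq F$ of $2$-power index and a nonzero homomorphism $\psi\colon F_1\to\Z$ such that multiplication by $D$ on the free $\cE[F_1]$-module $\cE[F]^a$ becomes invertible over the Novikov rings of both $\psi$ and $-\psi$.
\end{theorem}

Indeed, $D$ is invertible over the Hughes-free division ring by Lewin's theorem. One then applies \cite[Theorems~4.13 and~5.2]{Ki20}, extended to division rings in \cite[Theorem~5.10]{Ja21}, to the RFRS chain $F\geq F^2\geq(F^2)^2\geq\cdots$. The subgroup $F_1$ is a term of this chain.

\begin{theorem}[{Hrushovski; see \cite[Theorem~0.1]{Va14}}]\label{hrushovski}
Let $c_1,c_2\colon Z'\to Z$ be dominant morphisms of irreducible varieties over $\ov k$, with $Z$ defined over $\mathbb F_q$. There exist $z\in Z'(\ov k)$ and a power $\sigma$ of the $q$-Frobenius map such that $c_2(z)=\sigma(c_1(z))$.
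\end{theorem}

\subsection{From right ideals to subgroups}

For $H\leq F$, put $I_H=\sum_{g\in H}(g-1)R$. This right ideal is free on the elements $y-1$, where $y$ runs over a basis of $H$. Tensor products of $R$-modules are taken over $K$, with the diagonal action of $F$.

\begin{lemma}\label{flat}
If a right $R$-module $N$ embeds in both $(\cE^+)^m$ and $(\cE^-)^m$, then $N\otimes N$ is flat.
\end{lemma}

\begin{proof}
For a left module $M$ we have $\operatorname{Tor}_1^R(N\otimes N,M)=H_1(F,N\otimes N\otimes M)$. Since $H_1(F,W)=\ker(W^X\to W)$, the functor $H_1(F,-)$ is left exact and commutes with products. So it suffices to show that $H_1(F,W)=0$ for $W=\cE^+\otimes\cE^-\otimes M$.

Taking coefficients embeds $W$ in the space of functions $F\times F\to M$, where $F$ acts on $F\times F$ by diagonal right multiplication. The support of an element of $W$ meets each orbit $\{(g,ug)\mid g\in F\}$ in a set that is well-ordered in both directions, and hence finite. Thus $W$ embeds in a product of modules induced from the trivial group, and these have trivial $H_1$.
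\end{proof}

\begin{proposition}\label{subgroup}
Let $H_0\leq F$ be finitely generated, and let $P$ be a finitely generated right ideal with $I_{H_0}\leq P\leq I_F$. Suppose that a homomorphism $v\colon I_{H_0}\to R$ does not extend to $P$. Then there is a subgroup $H\geq H_0$ with $\rk H\leq\rk P$ such that $v$ does not extend to $I_H$.
\end{proposition}

\begin{proof}
We may assume that $n=\rk P$ is minimal among all such ideals. Regard $I_F$ as $R^X$, and set
\[
\ov P=I_F\cap P\cE^+=I_F\cap P\cE^-.
\]
The two intersections agree by Lewin's theorem. Let $n'=\dim P\cE^+\leq n$. Every finitely generated module between $P$ and $\ov P$ has a generating matrix of inner rank $n'$. It therefore lies in an $n'$-generated submodule of $I_F$, which lies in $\ov P$ by a dimension count. So the free module $\ov P$ has rank at most $n'$. Since $v$ does not extend to $\ov P$, we may assume that $P=\ov P$. Then $N=I_F/P$ satisfies the hypothesis of Lemma~\ref{flat}.

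There is no nonzero homomorphism $P/I_{H_0}\to R$. Otherwise $P=P'\oplus R^s$ with $s>0$ and $I_{H_0}\leq P'$, and $v$ would not extend to $P'$, contrary to minimality.

Write $\bar g$ for the image of $g\in F$ in $R/P$, and consider the $R$-homomorphism
\[
\delta\colon R\to R/P\otimes R/P,\qquad \sum ga_g\mapsto\sum(\bar g\otimes\bar g)a_g .
\]
If $\sum ga_g\in P$, then $\sum\bar ga_g=0$ and $\sum a_g=0$. Its image is therefore
\[
\sum\bigl((\bar g-\bar1)\otimes(\bar g-\bar1)\bigr)a_g\in N\otimes N.
\]
Moreover, $\delta(I_{H_0})=0$. A homomorphism from a finitely presented module to a flat module factors through a free module, so $\delta(P)=0$.

We have obtained a $K$-linear map on $R/P$ that sends every $\bar g$ to $\bar g\otimes\bar g$. If $\bar g=\sum\bar g_ia_i$ with the $\bar g_i$ independent, then applying this map gives $a_i^2=a_i$ and $a_ia_j=0$ for $i\ne j$. As $\bar g\neq0$, it equals one of the $\bar g_i$. Thus the distinct elements $\bar g$ are linearly independent. This means that $P=I_H$, where $H=\{g\mid g-1\in P\}$.
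\end{proof}

\subsection{Periodic functionals}

The aim of this subsection is the following criterion.

\begin{theorem}\label{periodic}
Let $L$ be a finitely presented left $k[F]$-module, and let $0\neq v\in L$. Suppose that, for every field $K\supseteq k$ with an action of $F$, every finitely presented quotient $L'$ of the $K*F$-module $K\otimes_kL$ in which $v$ survives satisfies $\chi(L')\leq\chi(L)$. Then there is a linear functional $\lambda\colon L\to k$, invariant under an open subgroup of $F$, with $\lambda(v)\neq0$.
\end{theorem}

We begin by presenting $L$ along the tree $T$, as with the partial modules of \cite{NJ26}. Choose a finite presentation with generators $m_j$, one of which is $v$, and with relators supported on words of length at most $n$, where $n\geq1$. Put
\[
M=\spn\{gm_j\mid |g|\leq n\},\qquad M_g=gM,\qquad M_{(g,x)}=M_g\cap M_{gx}.
\]
Then the sequence
\begin{equation}\label{tree}
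0\longrightarrow\bigoplus_eM_e\xrightarrow{\ \partial\ }\bigoplus_gM_g\longrightarrow L\longrightarrow0
\end{equation}
is exact. The map $\partial$ is injective because $T$ is a tree. For $|g|\leq n$, the element $gm_j$ lies in every vertex space between $1$ and $g$. Hence the copies of the $m_j$ in $M_1$ generate the cokernel of $\partial$ and satisfy the relators of $L$ there. For a finite subtree $C$, the same sequence over $C$ presents $M_C=\sum_{g\in C}M_g$.

Extend scalars to $\ov k$, keeping the notation. Let $K$ be the field of fractions of the symmetric algebra of $L$, with the induced action of $F$, and let $R=K*F$. Multiplication defines an $R$-homomorphism
\[
f\colon K\otimes L\to K,
\]
whose restriction to $M_C$ is a generic point of $M_C^*$. Let $\Omega$, $\Omega_g$ and $\Omega_e$ be the kernels of $f$ on $K\otimes L$, $K\otimes M_g$ and $K\otimes M_e$. Every $M_e$ contains a translate of $v$, so $f$ is nonzero on it. By the snake lemma, \eqref{tree} remains exact with $\Omega_e,\Omega_g,\Omega$ in place of $M_e,M_g,L$.

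For an edge $e$, the \textbf{ball} $B(e,r)$ is the set of vertices within distance $r$ of an endpoint of $e$.

\begin{lemma}\label{height}
There exist an open normal subgroup $F_1$, a nonzero homomorphism $\psi\colon F_1\to\Z$, an integer-valued function $\eta$ on the edges of $T$ with $\eta(ue)=\psi(u)+\eta(e)$ for $u\in F_1$, and an integer $\rho$, with the following property. Suppose that $c\in\bigoplus\Omega_{e'}$ is supported on $\{\eta\geq\eta(e)\}$ or on $\{\eta\leq\eta(e)\}$, and that $\partial c$ vanishes on $B(e,\rho)$. Then $c_e=0$.
\end{lemma}

\begin{proof}
The map $\partial\colon\bigoplus\Omega_e\to\bigoplus\Omega_g$ is an injection $R^a\to R^b$ of free modules. Suppose that its inner rank is less than $a$. Then its image lies in a free submodule of rank less than $a$, so $\Omega$ has a finitely presented submodule $\Omega'$ with $\chi(\Omega')<0$. Since $f(v)\neq0$, the quotient $(K\otimes L)/\Omega'$ contradicts the hypothesis of Theorem~\ref{periodic}. Hence $\partial$ has an $a\times a$ submatrix $D$ that is invertible over $\cE=\cE^+$.

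The ring homomorphism $R\to\cE[F]$ given by $\alpha g\mapsto(\alpha g)\cdot g$ preserves supports. The image of $D$ has inner rank $a$, because the augmentation sends it back to $D$. Apply Theorem~\ref{kielak} to this image. Fix a transversal for $F_1$, and give the vertex $us$ and the edges $(us,x)$ the height $\psi(u)$, where $u\in F_1$ and $s$ is in the transversal.

Truncating the two Novikov inverses gives matrices $Q^\pm$ over $\cE[F_1]$ such that $1-DQ^+$ strictly increases heights and $1-DQ^-$ strictly decreases them. If $e=(g,x)$ and $c$ is as in the statement, then $c$ and one of the elements $cDQ^\pm$ have the same coefficient at $g$. That coefficient depends only on the coefficients of $cD$ within a bounded distance $\rho$ of $g$, and these vanish.
\end{proof}

We now projectivize. Let $C$ be a finite subtree, let $J$ be a set of edges meeting $C$, and let $z\in\PP(M_C^*)$ be nonzero on $M_e$ for every edge $e$ meeting $C$. Put
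\[
s(z;C,J)=\dim\sum_{e\in J}\ker(z|_{M_e}),\qquad s(C,J)=\dim_K\sum_{e\in J}\Omega_e .
\]
Since $f$ is generic, the equality $s(z;C,J)=s(C,J)$ defines a dense open set. Call $z$ \textbf{regular} if this equality holds for all $J$. Let $\cX\subseteq\PP(M^*)$ be the set of regular points, for $C=\{1\}$, that are nonzero on $v$.

Identify each $M_g$ with $M$. A \textbf{configuration} assigns a point $z_g\in\cX$ to each vertex. It \textbf{matches along} $e$ if the two endpoints of $e$ induce the same point of $\PP(M_e^*)$. The configurations on $C$ that match along all its edges form a dense open subset $\cX_C$ of $\PP(M_C^*)$, since on a tree the scalars can be adjusted one edge at a time. For a subtree $C'\subseteq C$, the restriction $\cX_C\to\cX_{C'}$ is dominant.

These notions are invariant under translation, so they make sense on the graph
\[
\Delta=(U\cap\ker\psi)\backslash T,\qquad U\leq F_1 .
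\]
The function $\eta$ descends to $\Delta$, and $\Delta$ has arbitrarily large girth for small $U$. Write $B_e=B(e,\rho)$.

For a finite set $E$ of edges of $\Delta$, let $\cV(E)$ consist of the configurations that match along $E$ and are regular on every subtree with edges in $E$ and diameter at most $2\rho+1$. Only finitely many coordinates are constrained. We therefore regard $\cV(E)$ as a locally closed subset of $\cX^V$ for any sufficiently large finite set $V$ of vertices. Call $e\in E$ \textbf{extreme} if $\eta(e)$ is the largest or the smallest value of $\eta$ on the edges of $E$ that meet $B_e$.

\begin{lemma}\label{removal}
Let $U$ be small, let $e\in E$ be extreme, and let $\pi$ forget the coordinates in $B_e$. Suppose that $\cV(E\setminus e)$ is irreducible and $\cV(E)\neq\varnothing$. Then $\cV(E)$ is irreducible, and $\pi\cV(E)$ is dense in the closure $Z$ of $\pi\cV(E\setminus e)$.
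\end{lemma}

\begin{proof}
Let $E'$ be $E$ or $E\setminus e$. Let $C$ run over the components of the forest that $E'$ induces on $B_e$, and let $J_C$ be the set of edges of $E'$ that join $C$ to a vertex outside $B_e$. The coordinates outside $B_e$ prescribe a hyperplane $H_{e'}\leq M_{e'}$ for each $e'\in J_C$. A nonempty fibre of $\pi$ on $\cV(E')$ is thus an open subset of
\[
\prod_C\PP\Bigl(\bigl(M_C\big/\textstyle\sum_{e'\in J_C}H_{e'}\bigr)^*\Bigr).
\]
It is irreducible, and by regularity its dimension is
\[
d(E')=\sum_C\bigl(\dim M_C-1-s(C,J_C)\bigr).
\]

Removing $e$ cuts one component $C$ into $C_1$ and $C_2$. We claim that
\[
s(C,J_C)=s(C_1,J_{C_1})+s(C_2,J_{C_2}).
\]
Suppose that $\omega=\sum_{J_{C_1}}\omega_{e'}=\sum_{J_{C_2}}\omega_{e'}$ with $\omega_{e'}\in\Omega_{e'}$. Place each $\omega_{e'}$ at the endpoint of $e'$ in $C$. This gives a $0$-chain with zero image in $\Omega$. It is the boundary of a chain $c'$ on $C$, and $c'_e=\omega$. The boundary of $c=c'+\sum_{J_C}\omega_{e'}$ vanishes on $B_e$. Since $e$ is extreme, Lemma~\ref{height} gives $\omega=0$, which proves the claim. Consequently,
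\[
d(E\setminus e)-d(E)=\dim M_e-1 .
\]

Matching along $e$ is given locally by $\dim M_e-1$ equations. By Krull's theorem, every irreducible component of $\cV(E)$ has dimension at least
\[
\dim Z+d(E\setminus e)-(\dim M_e-1)=\dim Z+d(E).
\]
Every component therefore dominates $Z$ and contains the general fibre. Hence there is only one component.
\end{proof}

\begin{proposition}\label{gluing}
For small $U$, the variety $\cV(E)$ is nonempty and irreducible for every finite $E$.
\end{proposition}

\begin{proof}
Put $r=3\rho+1$, and let $B$ be a ball of radius $r$. We first observe that there is a constant $r'$, independent of $U$, $B$ and $E$, such that one of the following holds:
\begin{enumerate}
\item[(i)] $E$ has an extreme edge $e$ with $B_e\cap B=\varnothing$;
\item[(ii)] $E$ lies in the ball of radius $r'$ concentric with $B$.
\end{enumerate}
Indeed, if (i) fails, then all extreme edges are at bounded distance from $B$. The highest and lowest edges of $E$ are extreme, and adjacent edges have boundedly different heights. So $\eta(E)$ lies in an interval of bounded length. From a non-extreme edge $e$ we can pass to a strictly higher edge of $E$ meeting $B_e$. After boundedly many such steps we reach an extreme edge, and (ii) follows. Take $r'\geq r$, and take $U$ so small that balls of radius $r'$ in $\Delta$ span trees.

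Let $E_B$ be the set of edges of $E$ inside $B$. We prove by induction on $|E|$ that $\cV(E)$ is nonempty and irreducible, and that it dominates $\cV(E_B)\subseteq\cX^B$ for every ball $B$ of radius $r$. The empty set is trivial. By Lemma~\ref{removal}, it is enough to prove dominance.

In case (ii), $\cV(E)$ is a dense open subset of a product of varieties $\cX_C$. Each $C$ meets $B$ in a subtree or not at all, so dominance is clear.

In case (i), put $B'=B(e,r)$. The set $E_{B'}$ is a forest, so Lemma~\ref{removal} applies to it. Hence a general point of $\cV(E_{B'}\setminus e)$ can be changed on $B_e$ into a point of $\cV(E_{B'})$. By induction, this applies to the restriction to $B'$ of a general $z\in\cV(E\setminus e)$. Every condition defining $\cV(E)$ involves only vertices of $B'$ or no vertices of $B_e$. The changed configuration therefore lies in $\cV(E)$. It agrees with $z$ on $B$, and $\cV(E\setminus e)$ dominates $\cV(E_B)$ by induction.
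\end{proof}

\begin{proof}[Proof of Theorem~\ref{periodic}]
Fix $U$ as in Proposition~\ref{gluing}, and let $\tau$ generate the group $U/(U\cap\ker\psi)\cong\Z$, which acts freely and cocompactly on $\Delta$. For a finite set $W$ of vertices, the closures of the projections of $\cV(E)$ to $\cX^W$ decrease as $E$ grows. They stabilize at a nonempty irreducible variety $Z_W$. The projections $Z_{W'}\to Z_W$ are dominant for $W\subseteq W'$, and translation identifies $Z_{\tau W}$ with $Z_W$.

Let $W_0$ be a set of representatives for the vertices modulo $\tau$. Choose $W=W_0\cup\tau W_0\cup\dots\cup\tau^mW_0$ so that every edge has a translate inside $W$. Theorem~\ref{hrushovski} gives a power $\sigma$ of Frobenius and $z\in Z_{W\cup\tau W}(\ov k)$ with $z_{\tau y}=\sigma(z_y)$ for $y\in W$. Extend $z$ to $\Delta$ by the same rule. All our data are defined over $k$, so the extension matches along every edge. It takes its values in $\cX(\mathbb F_q)$ for a single $q$.

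Lift $z$ to $T$. By \eqref{tree}, it comes from a $k$-linear map $\mu$ from the original module $L$ to $\mathbb F_q$. This map is unique up to a scalar, and $\mu(v)\neq0$. The elements of $U$ that preserve $z$ form a normal subgroup $U_0$ with finite cyclic quotient. The group $U_0$ acts on $\mu$ through a character $U_0\to\mathbb F_q^\times$, whose kernel is open in $F$. Now compose $\mu$ with a linear map $\mathbb F_q\to k$ that is nonzero on $\mu(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fox}]
Let $H_0=\langle h\rangle$, and let $v\in k[F]^t$ be nonzero in $L_h$. For a subgroup $H\geq H_0$ with basis $y_1,\ldots,y_r$, write $h_j-1=\sum_i(y_i-1)b_{ij}$, and let $L_H$ be the quotient of $k[F]^t$ by the rows of $B=(b_{ij})$. By the chain rule, $L_H$ is a quotient of $L_h$. View $v$ as the homomorphism on $I_{H_0}$ that sends $h_j-1$ to $v_j$. Then $v=0$ in $L_H$ exactly when $v$ extends to $I_H$.

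Choose $H$ of minimal rank $r$ with $v\neq0$ in $L_H$. We check the hypothesis of Theorem~\ref{periodic} for $L_H$. Let $R=K*F$, and let $L'=R^t/J$ be a finitely presented quotient of $K\otimes L_H$ with $v\notin J$. Let the $n$ rows of a matrix $B'$ be a basis of $J$. Then $B=CB'$ for some $r\times n$ matrix $C$.

The columns of $C$ generate a right ideal $P$ with $I_{H_0}\leq P\leq I_H\cong R^r$ and $\rk P\leq n$. If $v$ extended to $P$, it would be a combination of the rows of $B'$, which it is not. Proposition~\ref{subgroup} and the minimality of $r$ now give $n\geq r$. Therefore
\[
\chi(L')=t-n\leq t-r\leq\chi(L_H).
\]
Let $\lambda$ be the functional given by Theorem~\ref{periodic}. The quotient of $L_H$ by the common kernel of the finitely many translates of $\lambda$ is as required.
\end{proof}

\section{Line patterns}\label{s:patterns}

\subsection{The module of a pattern}

A \textbf{pattern} in $F$ is a union $\cL$ of finitely many conjugacy classes of maximal cyclic subgroups. Its members are called \textbf{lines}. We identify a line $\ell$ with its axis in $T$ and write $F_\ell$ for the subgroup itself.

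For a locally constant function $\phi\colon\partial F\to k$, the corresponding \textbf{cut} is the sum of the lines on whose two ends $\phi$ differs. The cuts are spanned by the sums $\sum_{\ell\ni e}\ell$ over edges $e$ of $T$. Put
\[
L=L(F,\cL)=k[\cL]/\{\text{cuts}\}.
\]
We write $[\ell]$ for the class of a line, and $\spn A$ for the span of the classes of a set $A$ of lines.

\begin{corollary}\label{residual}
Every nonzero element of $L(F,\cL)$ is detected by a functional that is invariant under an open subgroup.
\end{corollary}

\begin{proof}
Let $w_1,\ldots,w_t$ be cyclically reduced generators of representatives $\ell_j$ of the classes of lines, and write $w_j-1=\sum_x(x-1)a_{xj}$. Then $\sum_ja_{xj}\ell_j$ is the sum of the lines through the edge $(x^{-1},x)$. In $F^+=F*\langle s_1,\ldots,s_t\rangle$, the elements $h_j=s_jw_js_j^{-1}$ generate freely, and
\[
h_j-1=(s_j-1)(w_j-1)s_j^{-1}+\sum_x(x-1)a_{xj}s_j^{-1}.
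\]
Hence $L_h\cong k[F^+]\otimes_{k[F]}L(F,\cL)$, and Theorem~\ref{fox} applies.
\end{proof}

Call $\cL$ \textbf{irreducible} if $\rk F\geq2$ and $F$ has no free splitting in which all lines are elliptic. The Whitehead graph $W_g$ has a vertex for each edge of $T$ at $g$ and an edge for each line through $g$. For an irreducible pattern, Whitehead's lemma provides a basis in which $W_g$ is connected and has no cut vertex \cite{CM11}. We always use such a basis.

In this section, $M_g$ denotes the edge space of $W_g$ modulo its cuts, and $M_e$ denotes the space on the lines through $e$ modulo their sum. The maps $M_e\to M_g$ are injective, since $W_g$ has no cut vertex. These spaces present $L$ as in \eqref{tree}, so they embed in $L$. Moreover, an element that lies in the sum of the vertex spaces on each side of $e$ lies in $M_e$.

\begin{lemma}\label{connected}
An irreducible pattern cannot be partitioned into two nonempty sets with independent spans.
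\end{lemma}

\begin{proof}
Any two edges of $W_g$ lie in a common minimal cut, and a minimal cut is a minimal relation in $L$. So all the lines through $g$ belong to the same part. Every edge of $T$ lies on a line, so this part does not depend on $g$.
\end{proof}

\subsection{Completed patterns}

Put $\hL=\varprojlim U\backslash\cL$, and let $\Gamma_\ell$ be the stabilizer of $\ell\in\hL$. Maximal cyclic subgroups are centralizers, and hence closed in $F$. Therefore $\cL\subseteq\hL$.

\begin{lemma}\label{lines}
The following hold.
\begin{enumerate}
\item[(a)] $\Gamma_\ell\cong\widehat\Z$, and $\Gamma_\ell\cap\Gamma_{\ell'}=1$ for distinct $\ell,\ell'\in\hL$.
\item[(b)] Given finitely many pairs $\ell\neq\ell'$, there are arbitrarily small $U$ with $\ov U\Gamma_\ell\cap\ov U\Gamma_{\ell'}=\ov U$ for each pair.
\item[(c)] A line $\ell\in\hL$ belongs to $\cL$ if and only if $\Gamma_\ell\cap F\neq1$.
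\end{enumerate}
\end{lemma}

\begin{proof}
If $p$ and $q$ are vertices of $\ell\in\cL$ in different $F_\ell$-orbits, then $qp^{-1}\notin UF_\ell$ for small $U$. So, for small $U$, every line covers an embedded circle in $U\backslash T$. A line is a component of the preimage of its circle, so different $U$-orbits give different circles. Two different embedded circles are part of a basis of $H_1(U,\Z)$.

It follows that, for $\ell\neq\ell'$ in $\hL$ and small $U$, generators of $\ov U\cap\Gamma_\ell$ and $\ov U\cap\Gamma_{\ell'}$ are part of a basis of the free $\widehat\Z$-module $\ov U^{\,\mathrm{ab}}$. This gives (a).

For (b), replace such a $U$ by $U'=[U,U]U^n$, where $n=|F:U|$. The elements of prime order in the images of $\Gamma_\ell$ and $\Gamma_{\ell'}$ in $F/U'$ lie in $U/U'$, where the two images are independent.

For (c), let $1\neq g\in\Gamma_\ell\cap F$. Add the axis of $g$ to the pattern and apply (a).
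\end{proof}

By (a), we may identify $\hL$ with a family of subgroups of $\Gamma$. A \textbf{cycle} is a continuous function $\lambda\colon\hL\to k$ that vanishes on all cuts. Equivalently, it is a functional on $L$ invariant under an open subgroup.

Let $c_\ell$ generate $\ov U\cap\Gamma_\ell$. A $\ov U$-invariant function $\lambda$ is a cycle exactly when
\[
\sum_{\ell\in\ov U\backslash\hL}\lambda(\ell)\,c_\ell=0\quad\text{in}\quad\ov U/\ov{U^2}=H_1(U\backslash T,k).
\]
Let $\LL$ be the quotient of the space $k[\hL]$ of finite sums by the sums on which all cycles vanish. The displayed condition shows that \emph{the $\Gamma$-module $\LL$ depends only on $\Gamma$ and $\hL$}, and not on the dense subgroup $F$. Stabilizers of elements of $\LL$ are closed.

For a finite set $A\subseteq\hL$, put $A_U=\cL\cap\ov UA$.

\begin{lemma}\label{span}
The map $L\to\LL$ is injective. For $a\in\cL$ and finite $A\subseteq\hL$, we have $[a]\in\spn A$ in $\LL$ if and only if $[a]\in\spn A_U$ in $L$ for all $U$.
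\end{lemma}

\begin{proof}
Injectivity is Corollary~\ref{residual}. Suppose that $[a]\notin\spn A_U$. Applying that corollary to
\[
L/\spn A_U=L(U,\cL\setminus A_U)
\]
gives a cycle that is nonzero on $a$ and vanishes on $A_U$, and hence on $A$. Conversely, a cycle that vanishes on $A$ also vanishes on $A_U$ for small $U$.
\end{proof}

A partition of $\hL$ is \textbf{orthogonal} if its blocks have independent spans in $\LL$. Equivalently, whenever $[a]\in\spn A$, the class $[a]$ is spanned by the members of $A$ in the block of $a$. By Lemmas~\ref{connected} and~\ref{span}, an irreducible pattern $\cL$ lies in one block of every orthogonal partition.

Our orthogonal partitions will come from forests. If $F$ acts cocompactly and without inversions on a tree $S$, put $\widehat S=\varprojlim U\backslash S$. The map $H_1(U^2\backslash S,k)\to H_1(U\backslash S,k)$ is zero, so
\begin{equation}\label{acyclic}
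\varprojlim H_1(U\backslash S,k)=0 .
\end{equation}
In particular, the abstract graph $\widehat S$ is a forest. Its \textbf{components} are always understood in the abstract sense, with respect to finite paths.

\subsection{Rigid patterns}

The \textbf{decomposition space} $\mathcal D$ is obtained from $\partial F$ by identifying the two ends of each line. An irreducible pattern is \textbf{rigid} if the complement of every set of at most two points of $\mathcal D$ is connected. In that case $F$ fixes a point in every action on a tree with cyclic or trivial edge stabilizers in which all lines are elliptic \cite{CM11,Ca16}. In this subsection, $\cL$ is rigid.

\begin{lemma}\label{segment}
The classes of the lines of $\cL$ are nonzero and distinct. Moreover, there is an $n$ with the following property. If $0\neq u\in M_e$ for every edge $e$ of a segment of length $2n+1$, then $u$ is the class of a line through the middle edge.
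\end{lemma}

\begin{proof}
A cut consisting of one or two lines would disconnect the complement of these points in $\mathcal D$. This proves the first statement.

Suppose that the second statement fails. Since the spaces $M_e$ are finite, there exist a bi-infinite geodesic $\gamma=(e_i)_{i\in\Z}$ and $0\neq u\in\bigcap M_{e_i}$ such that $u$ is not the class of a line through $e_0$. Write $u$ as the sum of a set $A_i$ of lines through $e_i$.

At the common vertex $g$ of $e_i$ and $e_{i+1}$, the sum $A_i+A_{i+1}$ is the coboundary of a function $\phi_g$ on the vertices of $W_g$. We may replace any $A_i$ by its complement and add a constant to any $\phi_g$. Working outwards from $e_0$, we can thus arrange that $\phi_g(e_i)=\phi_g(e_{i+1})=0$ for all $i$.

The remaining values of the $\phi_g$ colour the branches of $T$ that hang off $\gamma$. Every line other than $\gamma$ has the same colour on all of its ends that are not ends of $\gamma$. For a line through $e_0$, this colour records whether it belongs to $A_0$. So the colouring is a continuous function on the complement in $\mathcal D$ of the two ends of $\gamma$. By rigidity it is constant. Hence either $u=0$, or $\gamma$ is a line and $u=[\gamma]$. Both are contradictions.
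\end{proof}

A set $\mathcal A\subseteq\cL$ is \textbf{linearly closed} if it contains every line whose class lies in $\spn\mathcal A$.

\begin{lemma}\label{sparse}
For every $m\geq1$ there is a constant $D(m)$ with the following property. Let $\mathcal A\subseteq\cL$. Suppose that every ball of radius $D(m)$ about a vertex meets at most $m$ members of $\mathcal A$, and that every line meeting this ball whose class lies in their span belongs to $\mathcal A$. Then $\mathcal A$ is linearly closed.
\end{lemma}

\begin{proof}
Put $D=m(2n+1)$, and let $[a]=\sum_{\ell\in A}[\ell]$ with $A\subseteq\mathcal A$ finite. Choose $A$, and a vertex $p_\ell$ on each line of $A\cup\{a\}$, so that the convex hull $Y$ of these vertices is as small as possible. Root $Y$ at $p_a$. If $Y$ has depth at most $D$, then $a\in\mathcal A$ by hypothesis.

Otherwise, let $y$ be a deepest vertex, and let $o$ be its ancestor at distance $D$. For an edge $e$ of $[y,o]$, let $A_e$ be the set of $\ell\in A$ with $p_\ell$ below $e$. These sets are nonempty and nested. Their members meet the ball of radius $D$ about $o$, so they have at most $m$ elements. Hence $A_e$ is constant along $2n+1$ consecutive edges.

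The sum $u$ of this set lies in $M_e$ for each of these edges. By Lemma~\ref{segment}, either $u=0$ or $u=[\ell']$ for a line $\ell'$ through the middle edge. In the second case $\ell'\in\mathcal A$ by hypothesis. Delete $A_e$ from the relation. In the second case add $\ell'$, with $p_{\ell'}$ the upper end of the middle edge. The new hull lies in $Y\setminus\{y\}$, a contradiction.
\end{proof}

In particular, a set of lines at pairwise distance greater than $2D(1)$ is linearly closed.

\begin{proposition}\label{rigid}
Suppose that $\Gamma$ is also the prosoluble completion of a finitely generated free subgroup $F'$, and that $\hL$ is also the completion of a rigid pattern $\cL'$ in $F'$. Then $(F,\cL)$ and $(F',\cL')$ are conjugate in $\Gamma$.
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the bipartite graph on $\Gamma/F\sqcup\hL$ in which $\gamma F$ is joined to the lines of $\gamma\cL$.

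\smallskip
\emph{Step 1: $\mathcal I$ is a forest.} The components of $\widehat T$ are the cosets $\gamma F$. Each $\ell\in\hL$ determines a closed subgraph $|\ell|\subseteq\widehat T$, the inverse limit of its circles. A coset is adjacent to $\ell$ exactly when it meets $|\ell|$.

For $\ell\neq\ell'$, the intersection $|\ell|\cap|\ell'|$ is finite. Indeed, if it contains a vertex $\gamma$, then $\gamma^{-1}\ell$ and $\gamma^{-1}\ell'$ are among the finitely many lines of $\cL$ through $1$. This pair determines $\gamma$ by Lemma~\ref{lines}(a).

Suppose that $\gamma_1F,\ell_1,\ldots,\gamma_sF,\ell_s$ is an embedded circuit. Choose $p_i\in\gamma_iF\cap|\ell_i|$ and $q_i\in\gamma_{i+1}F\cap|\ell_i|$. By compactness, there is a chain $m_i\in\varprojlim C_1(U\backslash T,k)$ supported on $|\ell_i|$ with boundary $p_i+q_i$. Adding finite paths from $q_i$ to $p_{i+1}$ to $\sum m_i$ gives a chain without boundary, which vanishes by \eqref{acyclic}. Hence $m_1$ has finite support. So $p_1$ and $q_1$ lie in one coset, a contradiction.

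\smallskip
\emph{Step 2: the components of $\mathcal I$ give an orthogonal partition of $\hL$.} Call $A\subseteq\hL$ \emph{saturated} if $\cL\cap\gamma A$ is linearly closed for every $\gamma\in\Gamma$. We claim that if $A$ is finite and saturated, and $a\notin A$, then $[a]\notin\spn A$.

Translating, we may assume that $a\in\cL$. Let $m=|A|\geq1$, and let $\mathcal N$ be the finite set of lines that meet the ball of radius $D(m)$ about $1$. For $\ell\in\mathcal N$ and $\alpha\in A$, put $C(\ell,\alpha)=\{\gamma\mid\gamma\ell=\alpha\}$. Choose $U$ such that:
\begin{itemize}
\item $a\notin A_U$;
\item whenever some of the sets $C(\ell,\alpha)$ have empty intersection, so do their images in $\Gamma/\ov U$;
\item Lemma~\ref{lines}(b) holds for all pairs in $\mathcal N$.
\end{itemize}
For $g\in F$, let $\mathcal N_g=\mathcal N\cap g^{-1}A_U$. Suppose that $|\mathcal N_g|\geq2$. For each $\ell\in\mathcal N_g$ choose $\alpha_\ell$ with $g\in\ov UC(\ell,\alpha_\ell)$, and then choose $\gamma\in\bigcap C(\ell,\alpha_\ell)$. We have $\gamma^{-1}g\in\bigcap\ov U\Gamma_\ell=\ov U$, and so $\mathcal N_g=\mathcal N\cap\gamma^{-1}A$. Hence the hypothesis of Lemma~\ref{sparse} holds for $A_U$ at $g$. It also holds when $|\mathcal N_g|\leq1$, by Lemma~\ref{segment}. Thus $A_U$ is linearly closed, and Lemma~\ref{span} proves the claim.

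Singletons are saturated, so distinct members of $\hL$ have distinct classes. Now let $A$ be any finite set. Saturate it by repeatedly adjoining a line spanned by lines already present in a common translate $\gamma\cL$. The process stops, because $\spn A$ is finite. Each adjoined line is spanned by the members of $A$ in its own component of $\mathcal I$. By the claim, every line with class in $\spn A$ belongs to the saturation. This completes Step~2.

\smallskip
\emph{Step 3.} The module $\LL$ is the same for $F$ and $F'$. By Step~2, $\cL'$ lies in one component of $\mathcal I$. The group $F'$ acts on this tree with abelian edge stabilizers, and its lines are elliptic. By rigidity it fixes a vertex, which is a coset since $F'$ is not abelian. After conjugating, we have $F'\leq F$.

By symmetry, $F\leq\gamma F'\gamma^{-1}$ for some $\gamma$. Lemma~\ref{lines}(c) gives $\cL'\subseteq\cL\subseteq\gamma\cL'$. By Step~1 for $F'$, two different cosets of $F'$ have at most one common neighbour. So $\gamma\in F'$, and therefore $F=F'$ and $\cL=\cL'$.
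\end{proof}

\section{Recovering the JSJ decomposition}\label{s:jsj}

In this section, $w\in F$ is not a proper power, and the pattern $\cL$ of conjugates of $\langle w\rangle$ is irreducible. A \textbf{surface pattern} is the pattern of boundary subgroups of a compact surface of negative Euler characteristic. Its module is $k$, and every line has class $1$.

By \cite[Theorem~4.25]{Ca16}, $F$ acts cocompactly on a tree $S$ with the following properties.
\begin{enumerate}
\item[(J1)] $S$ is bipartite, with \textbf{cyclic} and \textbf{non-cyclic} vertices. The stabilizers of the cyclic vertices are distinct maximal cyclic subgroups. They include the members of $\cL$, and the corresponding vertices are called \textbf{marked}.
\item[(J2)] For a non-cyclic vertex $v$, the stabilizers of the edges at $v$ are distinct. They form a pattern $\cL_v$ in the finitely generated group $F_v$, which is rigid or a surface pattern.
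\item[(J3)] An unmarked cyclic vertex has valence at least $2$. If its valence is $2$, then it has a rigid neighbour.
\end{enumerate}
Here we have attached marked vertices of valence $1$ if $\langle w\rangle$ was not already a vertex group, and we have merged any surfaces that would violate (J3).

\begin{lemma}\label{vertex}
For every non-cyclic vertex $v$, the closure $\ov{F_v}$ is the prosoluble completion of $F_v$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lines}(a), for small $U$ the stabilizer $U_c$ of each cyclic vertex $c$ fixes all the edges at $c$. Choose elements $z_e\in U_e$, equivariantly under $U$, that are distinct for distinct edges at a cyclic vertex.

For $u\in U$ and $n\geq1$, let $p_n(u)$ be the product of the elements $z_e^{\pm n}$ along the path from $v$ to $uv$. The sign is positive when the path enters a cyclic vertex and negative when it leaves one. Then $u\mapsto p_n(u)u$ is an endomorphism of $U$, so its fixed subgroup is closed. If $uv\neq v$, then $p_n(u)=c_1^n\cdots c_s^n$, where the $c_i$ are nontrivial elements of different maximal cyclic subgroups. By ping-pong, this is nontrivial for large $n$. Thus $U_v$ is an intersection of fixed subgroups. So $U_v$ is closed in $F$, and hence so is $F_v$.

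It follows that the Stallings graph of $F_v$ embeds in $F_vU\backslash T$ for small $U$. Then $F_v$ is a free factor of the open subgroup $F_vU$, and the lemma follows. (This last step is due to Ribes and Zalesskii \cite{RZ94}.)
\end{proof}

For a finite set $B$ of cyclic vertices, let $\st(B)$ be the sum of all the edges at them.

\begin{lemma}\label{presentation}
The module $L(F,\cL)$ is the quotient of $\bigoplus_vL(F_v,\cL_v)$ by the elements $\st(c)$ with $c$ unmarked. The class of a marked vertex $c$ is $\st(c)$. Every edge $e$ of $S$ has a nonzero class $[e]\in L(F,\cL)$.
\end{lemma}

\begin{proof}
Attach half-open annuli to a rose along the loops of a pattern. The module of the pattern is the compactly supported cohomology $H^2_c(-,k)$ of the universal cover. By proper homotopy invariance, we may replace the rose by the graph of spaces for $S$, with a circle for each cyclic vertex and an annulus for each edge. The first two statements now follow from the long exact sequence for the closed subset formed by the lifts of these circles.

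Suppose that $[e]=0$. Then $e+\st(B)$ vanishes in every $L(F_v,\cL_v)$ for some finite set $B$ of unmarked vertices. By (J3), its support is a nonempty finite forest. No non-cyclic vertex is a leaf of it, because lines of $\cL_v$ have nonzero classes. The only possible leaf is therefore the cyclic endpoint of $e$, which is absurd.
\end{proof}

The marked vertices of $\widehat S$ are the members of $\hL$.

\begin{lemma}\label{orthogonal}
The components of $\widehat S$ give an orthogonal partition of $\hL$.
\end{lemma}

\begin{proof}
Let $[a]\in\spn A$ with $A$ finite and $a\notin A$. We may assume that $a\in\cL$. Let $Y_0,\ldots,Y_s$ be the convex hulls of the parts of $A\cup\{a\}$ in the different components, with $a\in Y_0$. By Lemma~\ref{span}, it suffices to show that $[a]\in\spn(A\cap Y_0)_U$ for arbitrarily small $U$.

For small $U$, the following hold:
\begin{enumerate}
\item[(1)] the edges at any cyclic vertex have distinct images in $U\backslash S$;
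\item[(2)] at a rigid vertex $v$, distinct edges with the same image in $U\backslash S$ are lines of $\cL_v$ at distance greater than $2D(1)$;
\item[(3)] the trees $Y_j$ embed in $U\backslash S$ at pairwise distance greater than $12$.
\end{enumerate}
For (2), note that there are finitely many orbits of pairs of lines at distance at most $2D(1)$, and that the cyclic endpoints of each such pair are separated by small $U$. Now replace $U$ by the preimage of a characteristic subgroup of $2$-power index in $\pi_1(U\backslash S)$, chosen to make the girth large. Then the $6$-neighbourhoods of the $Y_j$ in $U\backslash S$ are disjoint trees.

Enlarge $Y_j$ by all the edges at its cyclic vertices. Then add every path of length $2$ that leaves the resulting tree through an unmarked vertex of valence $2$ and ends at a surface vertex. By (J3), the tree $N_j$ so obtained has no further path of this kind. It lies within distance $3$ of $Y_j$ and contains all the edges at its cyclic vertices. Let $\widetilde N\subseteq S$ be the preimage of $\bigcup N_j$.

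By Lemmas~\ref{span} and~\ref{presentation}, there is a finite set $B\ni a$ of cyclic vertices, whose other marked members lie in $A_U$, such that $\st(B)$ vanishes in every $L(F_v,\cL_v)$. Let $Z$ be the component of the support of $\st(B)$ that contains $a$. The classes of the marked vertices of $Z$ sum to zero. It therefore suffices to prove that $Z\subseteq\widetilde N$, for then $Z$ lies over $N_0$.

Suppose not. Collapse each component of $Z\cap\widetilde N$ to a point, and call these points special. All the other vertices have valence at least $2$. Root the resulting tree at $a$, and let $c$ be the parent of a deepest leaf. It is an unmarked cyclic vertex outside $\widetilde N$. By (1) and the choice of neighbourhoods, only one edge joins it to $\widetilde N$. All its children are leaves, hence special, so $c$ has valence $2$. Its parent $v$ lies outside $\widetilde N$, and by the construction of the $N_j$ it is rigid.

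Every child $c'$ of $v$ lies outside $\widetilde N$, so it has a child. That child is a deepest leaf, and hence special. In $U\backslash S$ there is only one path of length $2$ from the image of $v$ to $\bigcup N_j$. Therefore all the edges from $v$ to its children have the same image. By (2) and Lemma~\ref{sparse}, they form a linearly closed subset of $\cL_v$. But their classes sum to the class of the edge from $v$ to its parent. This is a contradiction.
\end{proof}

Let $\Theta$ be the component of $\widehat S$ containing the image of $S$, and let $\Pi$ be its stabilizer in $\Gamma$. The edges of $\widehat S$ at a vertex $y$ of $S$ are the $\ov{F_y}$-translates of the edges of $S$ at $y$. It follows that $\Pi$ is generated, as an abstract group, by $F$ and the groups $\ov{F_y}$. Moreover, $\Pi\backslash\Theta=F\backslash S$.

\begin{proposition}\label{trees}
Suppose that $\Gamma$ is also the prosoluble completion of a finitely generated free subgroup $F'\ni w$ in which $w$ satisfies the assumptions of this section. Define $S'$, $\Theta'$ and $\Pi'$ accordingly. Then $\Pi=\Pi'$, and there is a $\Pi$-equivariant isomorphism $\Theta\to\Theta'$.
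\end{proposition}

\begin{proof}
The groups $F$ and $F'$ give the same $\hL$, and hence the same $\LL$. By Lemma~\ref{orthogonal} for $F'$, the pattern $\cL$ lies in $\Theta'$. So $F\leq\Pi'$, and $L(F,\cL)$ lies in the summand of $\LL$ that belongs to $\Theta'$.

Let $y$ be a cyclic or surface vertex of $S$, and let $e$ be an edge at $y$. A subgroup of finite index in $F_y$ fixes the nonzero class $[e]$, and so does its closure. Since $\Gamma$ permutes the summands of $\LL$, we get $\ov{F_y}\leq\Pi'$.

Fix a vertex $o\in\Theta'$. The sets $\{g\in\ov{F_y}\mid d(o,go)\leq n\}$ are closed by compactness of $\widehat{S'}$, and they cover $\ov{F_y}$. By Baire's theorem one of them contains a coset of an open subgroup. So $\ov{F_y}$ has a bounded orbit, and it fixes a vertex of $\Theta'$.

In particular, the edge groups of $S$ are elliptic in $\Theta'$. The edge stabilizers of $\Theta'$ are abelian. So each rigid group $F_v$ fixes a vertex of $\Theta'$, and so does its closure. Hence $\Pi\leq\Pi'$. By symmetry, $\Pi=\Pi'$, and the two trees have the same elliptic subgroups.

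It remains to reconstruct $\Theta$ from these subgroups and $w$. A nonabelian subgroup fixes at most one vertex. So the non-cyclic vertices correspond to the maximal nonabelian elliptic subgroups. Now apply Lemma~\ref{lines}(a) to the pattern of all cyclic vertices. It shows that a nontrivial element fixes at most one cyclic vertex $c$, and that its centralizer is then $\Pi_c$. Consequently, a cyclic and a non-cyclic vertex are adjacent exactly when their stabilizers intersect nontrivially. Finally, by (J3), the groups $\Pi_c$ are precisely the $\Pi$-conjugates of $\ov{\langle w\rangle}$ and the centralizers of the nontrivial intersections of two different non-cyclic vertex groups.
\end{proof}

\begin{corollary}\label{iso}
In the situation of Proposition~\ref{trees}, there is an isomorphism $F\to F'$ that fixes $w$.
\end{corollary}

\begin{proof}
Identify $\Theta$ with $\Theta'$. The two graphs of groups then have the same underlying graph, and the same indices $d_e=|\Pi_c:\Pi_e|$ at cyclic vertices.

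Choose generators of the cyclic vertex groups of $F\backslash S$, taking $w$ at the marked vertex. Extend them equivariantly to generators $z_c$ of all the groups $\Pi_c$. Define $z'_c$ in the same way for $F'$. Then $z_c=(z_c')^{\kappa_c}$, where $\kappa_c\in\widehat\Z^\times$ depends only on the orbit of $c$ and equals $1$ at the marked vertices. Inverting some of the unmarked $z_c'$, we may assume that
\[
\kappa_c\equiv1\pmod3\quad\text{for all }c .
\]
Put $z_e=z_c^{d_e}$ and $z'_e=(z'_c)^{d_e}$.

Let $v$ be a non-cyclic vertex. Let $G$ and $G'$ be conjugates of the corresponding vertex groups of $F$ and $F'$ that are dense in $\Pi_v$. By Lemma~\ref{vertex}, $\Pi_v$ with its edge groups is the completion of both $G$ and $G'$ with their patterns. The associated module $\LL$ has dimension $1$ for a surface pattern and larger dimension for a rigid pattern. So the two patterns are of the same kind. We claim that some isomorphism $G\to G'$ takes the conjugacy class of $z_e$ to that of $z'_e$, for every orbit of edges at $v$.

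In the rigid case, Proposition~\ref{rigid} allows us to assume that $G=G'$, with the same pattern. For a line $e$ of this pattern, both $z_e$ and $z'_e$ generate $G\cap\Pi_e\cong\Z$. So $\kappa_c=\pm1$, and hence $\kappa_c=1$. The identity map is as required.

In the surface case, the two surfaces have the same Euler characteristic, and their boundary components are in bijection. The classes of $z_e$ and $z'_e$ agree in
\[
H_1(G,\mathbb F_3)=\Pi_v^{\mathrm{ab}}\otimes\mathbb F_3=H_1(G',\mathbb F_3).
\]
For a nonorientable surface these boundary classes are independent. For an orientable surface they satisfy a single relation, whose signs compare the loops $z_e$ with the boundary orientation. Thus the two surfaces are both orientable or both nonorientable, and in the first case they have the same signs up to a global change. By the classification of surfaces, some homeomorphism matches the oriented boundary loops. This proves the claim.

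These isomorphisms, together with $z_c\mapsto z'_c$, form an isomorphism of graphs of groups. The resulting isomorphism $F\to F'$ takes $w$ to a conjugate of $w$, and we correct it by an inner automorphism.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first pass to the completion, following \cite[Theorem~2.2]{HMP20}. Let $G$ be finite and soluble, and let $g\in G^t$. By induction on $|G|$, there are as many epimorphisms $F\to G$ with $h\mapsto g$ as there are with $h'\mapsto g$.

Let $U_n$ be the intersection of the kernels of all homomorphisms from $F$ to soluble groups of order at most $n$. Some epimorphism $F\to F/U_n$ takes $h$ to the image of $h'$. It is trivial on $U_n$, so it induces an automorphism of $F/U_n$. By compactness, there is $\theta\in\Aut(\Gamma)$ with $\theta(h)=h'$.

\smallskip
\emph{The case of one word.} Let $h=w\neq1$, and put $F'=\theta^{-1}(F)$. Then $w\in F\cap F'$, and we need an isomorphism $F\to F'$ that fixes $w$.

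Write $w=u^n=(u')^{n'}$, where $n,n'>0$ and $u,u'$ are not proper powers in $F,F'$. By Lemma~\ref{lines}(a), the centralizer of $w$ in $\Gamma$ is $\ov{\langle u\rangle}=\ov{\langle u'\rangle}\cong\widehat\Z$. Comparing indices gives $n=n'$, and then $u=u'$. So we may assume that $w$ is not a proper power in either group.

Let $A\leq F$ and $A'\leq F'$ be the smallest free factors that contain $w$. We claim that $A\leq\ov{A'}$. This is clear if $A=\langle w\rangle$. Otherwise, consider the map
\[
\hL=\Gamma/\ov{\langle w\rangle}\longrightarrow\Gamma/\ov{A'} .
\]
Take a basis of $F'$ that extends a basis of $A'$. All the lines through an edge of its Cayley tree lie in one fibre of this map. So the product of a cycle with a continuous function on $\Gamma/\ov{A'}$ is again a cycle, and the fibres form an orthogonal partition. The $A$-conjugates of $\langle w\rangle$ form an irreducible pattern in $A$. Its module induces $L(F,\cL)$, and hence embeds in $\LL$. By Lemma~\ref{connected}, these conjugates lie in one fibre. This proves the claim.

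By symmetry, $\ov A=\ov{A'}$. This group is the prosoluble completion of both $A$ and $A'$, so they have the same rank. If this rank is $1$, then $A=A'$. Otherwise, Corollary~\ref{iso} gives an isomorphism $A\to A'$ that fixes $w$. In both cases we obtain the required isomorphism by matching complementary free factors.

\smallskip
\emph{The general case.} Suppose that $\langle h\rangle=\langle u\rangle$ is cyclic. Then $\theta(u)\in F$. An automorphism of $F$ that takes $u$ to $\theta(u)$ also takes $h$ to $h'$.

Suppose that $\langle h\rangle$ is not cyclic. By Lee's theorem \cite{Le02}, there is a word $\omega$ in $t$ letters with two properties. First, $\omega(g)=1$ only when the tuple $g\in F^t$ generates a cyclic subgroup. Second, $\omega(g)=\omega(g')\neq1$ only when $g$ and $g'$ are simultaneously conjugate. Since $\theta(\omega(h))=\omega(h')$, the case of one word gives $\alpha\in\Aut(F)$ with $\omega(\alpha(h))=\omega(h')\neq1$. Hence $\alpha(h)$ is conjugate to $h'$.
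\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For a soluble group $G$ of order at most $n$, the measure $\mu_{h,G}$ depends only on $h$ modulo $U_n$. So every tuple in the closure of the orbit of $h$ induces the same measures as $h$ on finite soluble groups, and Theorem~\ref{main} applies. If $h$ induces the uniform measure on all finite soluble groups, then $t\leq\rk F$. Now apply Theorem~\ref{main} to $h$ and a tuple of $t$ elements of $X$.
\end{proof}

\end{document}
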